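\documentclass{amsart}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\cat}[1]{\mathcal{#1}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Alg}{Alg}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
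\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\THC}{THC}

\begin{document}

\title{The McClure-Smith Conjecture and the Converse of Deligne's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the McClure-Smith Conjecture: after a right Bousfield localization, totalization is a Quillen equivalence between algebras over the $n$-th lattice path operad and $E_n$-algebras. We use this to prove the converse of Deligne's conjecture: every rational $E_2$-algebra without negative cohomology is the Hochschild complex of an ordinary associative algebra. We determine the fields over which this holds, and we show that every $E_2$-ring spectrum is the topological Hochschild cohomology of a ring spectrum.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Totalization of cosimplicial objects is one of the main sources of $E_n$-algebras in homotopy theory. It produces the multiplicative structure on the cochains of a space, on iterated loop spaces, and on spaces of long knots. It also produces the $E_2$-structure on the Hochschild complex of an associative algebra, whose existence was Deligne's conjecture \cite{MS-deligne} and which induces Gerstenhaber's product and bracket \cite{gerstenhaber}. McClure and Smith \cite{MS-cubes, MS-intro} found the common explanation, a combinatorial structure on a cosimplicial object that makes its totalization an $E_n$-algebra. Batanin and Berger \cite{BB-lattice} identified this structure as an action of a colored operad $\cL_n$, the lattice path operad of complexity $n$.

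Much less is known about which $E_n$-algebras arise in this way. The McClure-Smith Conjecture predicts that all of them do, and that totalization is an equivalence of homotopy theories. Batanin and White \cite[\S5]{BW} name it as a motivation for lifting Bousfield localizations to categories of algebras, and White and Yau \cite{WY} developed the lifting theory for right localizations. For $n=2$ there is a sharper question: which $E_2$-algebras are Hochschild complexes? Gerstenhaber and Schack \cite{GS-simplicial} realized the cohomology rings of simplicial complexes. Batanin and Markl \cite{BM} proved that the operad of all natural multilinear operations on Hochschild cochains is an $E_2$-operad, which limits the operations but does not say which algebras occur. In this paper we prove the conjecture and use it to answer the sharper question.

We work in spaces, spectra, and chain complexes over a field of characteristic zero. In the first two cases $\Tot$ denotes the homotopy invariant totalization of \cite[\S15]{MS-cubes}. Our first result is the conjecture (Theorem \ref{thm:MS} below).

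\begin{theorem}\label{main:MS}
For $1\le n\le\infty$, the category of $\cL_n$-algebras has a right Bousfield localization at the $\Tot$-equivalences, and $\Tot$ is a Quillen equivalence from this localization to the category of $E_n$-algebras.
\end{theorem}

Algebras over $\cL_2$ are multiplicative operads, and the Hochschild complex of $B$ is the totalization of its endomorphism operad. Our main theorem says that these very special $\cL_2$-algebras already give everything that their grading allows. It is proven as Theorems \ref{thm:omnibus} and \ref{thm:fields}. Associative algebras are always unital and ungraded.

\begin{theorem}\label{main:deligne}
Let $k$ be an algebraic extension of $\Q$ and let $A$ be an $E_2$-algebra over $k$. The following are equivalent:
\begin{enumerate}
\item $H^i(A)=0$ for $i<0$.
\item $A$ is weakly equivalent to the totalization of a multiplicative operad in $k$-vector spaces.
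\item $A$ is weakly equivalent to the Hochschild complex of an associative $k$-algebra.
\end{enumerate}
In particular, every non-negatively graded Gerstenhaber algebra over $k$ is the Hochschild cohomology of an associative $k$-algebra. This last statement is false over every field that is not algebraic over $\Q$.
\end{theorem}

Thus Deligne's conjecture is a complete description of rational Hochschild complexes. The algebras we construct are in general infinite dimensional. Over other fields the obstructions come from derivations of the field or from lifting modulo $p^2$. Over the sphere spectrum there is no obstruction (Theorem \ref{thm:spectra} below).

\begin{theorem}\label{main:spectra}
Every $E_2$-ring spectrum is equivalent, as an $E_2$-ring, to the topological Hochschild cohomology of an associative ring spectrum.
\end{theorem}

In Section \ref{sec:coloc}, we compute the left adjoint of $\Tot$ and prove Theorem \ref{main:MS}. This turns an $E_2$-algebra into a differential graded multiplicative operad. In Section \ref{sec:degree-zero}, we remove the grading from that operad, as needed for item (2). In Section \ref{sec:prescribed}, we construct an algebra over a given multiplicative operad whose Hochschild complex is equivalent to the operad, as needed for item (3). In Section \ref{sec:realization}, we assemble the main theorem, give the counterexamples over other fields, and treat ring spectra.

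\section{Preliminaries}

Throughout, $\V$ is one of the following combinatorial, right proper model categories: $\Delta$-generated spaces, symmetric spectra of such spaces with the positive stable model structure, or unbounded complexes over a field $k$ of characteristic zero. Complexes are graded cohomologically. We write $\V_0$ for spaces in the first two cases and for complexes in the third, so that $\V$ is enriched and tensored over $\V_0$. Algebras in $\V$ over any colored operad in $\V_0$ have a transferred model structure \cite{PS-admissible, PS-spectra}. It is again combinatorial and right proper.

\subsection{Localizations and Modules over Operads}

Let $\cat{K}$ be a set of cofibrant objects in a model category $\cat{M}$. A map $f$ is a \emph{$\cat{K}$-colocal equivalence} if the map of derived mapping spaces $\map(K,f)$ is a weak equivalence for all $K\in\cat{K}$. The right Bousfield localization $R_{\cat{K}}\cat{M}$ has these maps as weak equivalences and has the same fibrations as $\cat{M}$. We use three known results.

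\begin{theorem}[{\cite[\S5]{barwick}, \cite[3.3.18]{hirschhorn}}]\label{thm:right-loc}
If $\cat{M}$ is combinatorial and right proper, then $R_{\cat{K}}\cat{M}$ exists. A right Quillen functor out of $\cat{M}$ remains right Quillen on $R_{\cat{K}}\cat{M}$ if it takes colocal equivalences between fibrant objects to weak equivalences.
\end{theorem}

For a symmetric sequence $M$, put $M\circ A=\coprod_r M(r)\otimes_{\Sigma_r}A^{\otimes r}$. If $M$ is a right module and $A$ an algebra over an operad $\cE$, then $M\circ_{\cE}A$ is the coequalizer of $M\circ(\cE\circ A)\rightrightarrows M\circ A$.

\begin{theorem}[{\cite[15.1.A]{fresse-modules}}]\label{thm:fresse}
Let $\cE$ be a $\Sigma$-cofibrant operad in $\V_0$ and let $A$ be a cofibrant $\cE$-algebra in $\V$. A weak equivalence $M\to N$ of $\Sigma$-cofibrant right $\cE$-modules induces a weak equivalence $M\circ_{\cE}A\to N\circ_{\cE}A$.
\end{theorem}

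For spectra one applies this to the ordinary stable model structure, in which a positively cofibrant algebra is still cofibrant.

\begin{theorem}[{\cite{BK}, \cite[\S6.3.7]{kerodon}}]\label{thm:poset}
Every small $\infty$-category $\cat{I}$ is a localization of a poset $P$. In particular, restriction along $P\to\cat{I}$ is fully faithful on diagrams in any $\infty$-category.
\end{theorem}

When $\cat{I}$ is an ordinary category, we may take diagrams in the derived $\infty$-category of $k$. So restriction preserves $\Ext$ groups between diagrams of vector spaces.

\subsection{Lattice Path Operads}

The following definition is from \cite{BB-lattice}.

\begin{defn}
The operad $\cL_n$ has colors $0,1,2,\dots$. An element of $\cL_n(m_1,\dots,m_r;m)$ is a word in the letters $1,\dots,r$, in which $i$ occurs $m_i+1$ times, cut by $m$ bars into $m+1$ possibly empty blocks. The subword on any two letters is required to change letter at most $n$ times. Composition at the $i$-th input replaces the successive occurrences of $i$ by the successive blocks of another word.
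\end{defn}

The category of unary operations is $\Delta$, and $\Sigma_r$ acts freely on the set of words in $r$ letters. For cosimplicial objects $X_1,\dots,X_r$, put
\[
\xi_r(X_1,\dots,X_r)^m=\int^{m_1,\dots,m_r}\cL_n(m_1,\dots,m_r;m)\cdot X_1^{m_1}\otimes\dots\otimes X_r^{m_r}.
\]
Then $\cL_n$-algebras are the algebras over the monad $\Xi X=\coprod_r\xi_r(X,\dots,X)/\Sigma_r$ on $\V^\Delta$. They are the $\Xi^n$-algebras of \cite{MS-cubes}.

Let $\delta^m$ be the classifying space of $\Delta/[m]$ in the topological cases, and the normalized chain complex of the $m$-simplex in the algebraic case. Then $\delta$ is a projectively cofibrant replacement of the unit in $\V_0^\Delta$. Hence $\Tot X=\Hom_\Delta(\delta,X)$ is the homotopy limit of $X$ when $X$ is levelwise fibrant. For complexes it is the product total complex of the conormalization. A \emph{$\Tot$-equivalence} is a map that induces a weak equivalence of homotopy limits.

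Put $W(r)=\xi_r(\delta,\dots,\delta)$ and $\cD_n(r)=\Tot W(r)$. The evaluation maps $\delta\otimes\cD_n(s)\to W(s)$ and composition in $\cL_n$ give maps
\[
W(r)\otimes\cD_n(s_1)\otimes\dots\otimes\cD_n(s_r)\to\xi_r(W(s_1),\dots,W(s_r))\to W(s_1+\dots+s_r).
\]
These make $\cD_n$ an operad and $W$ a cosimplicial right $\cD_n$-module, and evaluation $\delta\otimes\cD_n\to W$ is a map of right modules. For an $\cL_n$-algebra $X$, the operad $\cD_n$ acts on $\Tot X$ by the adjoint of
\begin{equation}\label{eq:action}
\delta\otimes\cD_n(r)\otimes(\Tot X)^{\otimes r}\to W(r)\otimes(\Tot X)^{\otimes r}\to\xi_r(X,\dots,X)\to X.
\end{equation}

\begin{theorem}[{\cite[\S15]{MS-cubes}, \cite[\S3]{BB-lattice}}]
The operad $\cD_n$ is weakly equivalent to the little $n$-cubes operad, or to its chains in the algebraic case.
\end{theorem}

We put $\cE_n=|\mathrm{Sing}\,\cD_n|$ in the topological cases and $\cE_n=\cD_n$ for complexes. This is a $\Sigma$-cofibrant operad with a weak equivalence to $\cD_n$. By an \emph{$E_n$-algebra} in $\V$ we mean an $\cE_n$-algebra.

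\subsection{Multiplicative Operads}

A \emph{multiplicative operad} is a nonsymmetric operad $\cO$ with a map from the nonsymmetric operad $\Ass$ of unital associative algebras. Write $\mu\in\cO(2)$ and $e\in\cO(0)$ for the images of the product and the unit. Multiplicative operads are the same as $\cL_2$-algebras \cite{MS-cubes, BB-lattice}. The cosimplicial operators on $f\in\cO(p)$ are
\[
d^0f=\mu\circ_2f,\qquad d^{p+1}f=\mu\circ_1f,\qquad d^if=f\circ_i\mu,\qquad s^{i-1}f=f\circ_ie,
\]
where $1\le i\le p$. If $\cO$ is an operad in ungraded modules, then $\Tot\cO$ has the same cohomology as the complex $\cO(\bullet)$ with differential $d=\sum(-1)^id^i$.

\begin{example}
For an associative algebra $B$, the endomorphism operad $\End_B(p)=\Hom(B^{\otimes p},B)$ is multiplicative, and $\Tot\End_B$ is the normalized Hochschild complex. This is the $E_2$-algebra meant in Theorem \ref{main:deligne}. Its cohomology is $HH^*(B)$ with Gerstenhaber's operations. In the same way, a diagram $X$ of associative algebras has a multiplicative operad $\End_X$, consisting of the natural maps $X^{\otimes p}\to X$.
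\end{example}

\begin{example}[\cite{GV}]\label{ex:cochains}
For a simplicial set $K$, the spaces of functions $k^{K_p}$ form an operad. For $f$ of arity $p$ and $g$ of arity $q$, composition is
\[
(f\circ_ig)(\sigma)=f\big(\sigma(0,\dots,i-1,i+q-1,\dots,p+q-1)\big)\cdot g\big(\sigma(i-1,\dots,i+q-1)\big).
\]
The constant functions $1$ make it multiplicative, and the resulting cosimplicial structure is the usual one.
\end{example}

\section{Colocalizing a category of algebras}\label{sec:coloc}

Call a cosimplicial object \emph{homotopically constant} if all its structure maps are weak equivalences. The nerve of $\Delta$ is contractible. So if $X$ is homotopically constant and levelwise fibrant, evaluation at a vertex of $\delta^m$ is a weak equivalence $\Tot X\to X^m$. We will show that the left adjoint of $\Tot$ produces homotopically constant algebras. The geometric input is due to McClure and Smith.

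\begin{lemma}\label{lem:constant}
Each $W(r)$ is homotopically constant and levelwise $\Sigma_r$-cofibrant.
\end{lemma}

\begin{proof}
For $r=0$ it is constant. For $r\ge1$, let $Y^m$ be the realization of the $r$-fold simplicial set $\cL_n(-,\dots,-;m)$. In the topological cases $W(r)^m$ is the classifying space of its category of elements, so it is naturally weakly equivalent to $Y^m$. In the algebraic case $W(r)^m$ is the cellular chain complex of $Y^m$. In both cases $\Sigma_r$ permutes the cells freely.

A point of $Y^m$ is a word with bars, together with a length for each occurrence of a letter, such that each letter has total length one. Laying the occurrences end to end gives a coloring of the interval $[0,r]$, which is a point of $Y^0$. The bars give $m$ weakly increasing points of this interval. This is the homeomorphism $Y^m\cong Y^0\times\Delta^m$ of \cite[\S12]{MS-cubes}. Hence $[m]\to[0]$ induces a weak equivalence, and by the two out of three property so does every map of $\Delta$.
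\end{proof}

\begin{proposition}\label{prop:adjoint}
The functor $\Tot\colon\Alg_{\cL_n}(\V)\to\Alg_{\cE_n}(\V)$ has a left adjoint $\Phi$, given by $(\Phi A)^m=W^m\circ_{\cE_n}A$. If $A$ is cofibrant, then the map $\delta\otimes A\to\Phi A$ adjoint to the unit is a levelwise weak equivalence.
\end{proposition}

\begin{proof}
For $Y\in\V$ we have $\Xi(\delta\otimes Y)=W\circ Y$. So maps of $\cL_n$-algebras $W\circ Y\to X$ correspond to maps $Y\to\Tot X$ in $\V$. Let $f\colon A\to\Tot X$ be a map in $\V$. By \eqref{eq:action}, the two composites
\[
W\circ(\cE_n\circ A)\rightrightarrows W\circ A\to X
\]
correspond to the two maps $\cE_n\circ A\to\Tot X$ whose equality says that $f$ is a map of algebras. The coequalizer is therefore the value of the left adjoint. It is a reflexive coequalizer, so it is computed levelwise.

Now consider the map of right $\cE_n$-modules $\delta^m\otimes\cE_n\to W^m$. Restricted to a vertex of the contractible object $\delta^m$, it is the composite
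\[
\cE_n(r)\to\Tot W(r)\to W(r)^m.
\]
By Lemma \ref{lem:constant}, it is thus a weak equivalence of $\Sigma$-cofibrant modules. Applying $-\circ_{\cE_n}A$ gives the map $\delta^m\otimes A\to(\Phi A)^m$, which is a weak equivalence by Theorem \ref{thm:fresse}.
\end{proof}

\begin{theorem}\label{thm:MS}
For $1\le n\le\infty$, there is a model structure on $\Alg_{\cL_n}(\V)$ whose fibrations are the levelwise fibrations and whose weak equivalences are the $\Tot$-equivalences. For this structure, the adjunction
\[
\Phi\colon\Alg_{\cE_n}(\V)\rightleftarrows\Alg_{\cL_n}(\V):\Tot
\]
is a Quillen equivalence.
\end{theorem}

\begin{proof}
Since $\delta$ is projectively cofibrant, $\Tot$ is right Quillen for the transferred model structure. Choose a set of cofibrant objects $G\in\V$ such that the functors $\map(G,-)$ detect weak equivalences, and let $\cat{K}$ consist of the algebras $\Xi(\delta\otimes G)$. For fibrant $X$ we have $\map(\Xi(\delta\otimes G),X)\simeq\map(G,\Tot X)$. So the $\cat{K}$-colocal equivalences are the $\Tot$-equivalences. Theorem \ref{thm:right-loc} gives the model structure and shows that $\Tot$ is still right Quillen.

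By construction, $\Tot$ reflects weak equivalences between fibrant objects, so it remains to examine the derived unit. Let $A$ be cofibrant, and let $\Phi A\to X$ be a levelwise weak equivalence to a fibrant algebra. By Proposition \ref{prop:adjoint}, $\delta\otimes A\to X$ is a levelwise weak equivalence. Hence $X$ is homotopically constant, and both $\Tot X\to X^0$ and the composite $A\to\Tot X\to X^0$ are weak equivalences. So $A\to\Tot X$ is a weak equivalence.
\end{proof}

\begin{remark}
The fibrations and weak equivalences of Theorem \ref{thm:MS} are created in the right Bousfield localization of $\V^\Delta$ at the objects $\delta\otimes G$. So this model structure is a lift of that localization along the monad $\Xi$, as proposed in \cite[\S5]{BW}.
\end{remark}

\section{Operads concentrated in degree zero}\label{sec:degree-zero}

The previous section realizes an $E_2$-algebra $A$ over $k$ by a multiplicative operad in complexes, each of whose terms is quasi-isomorphic to $A$. We now trade the internal grading for the cosimplicial one. The method is to kill positive cohomology by cells of non-negative degree, as in the theory of affine stacks \cite{toen, MM}. It works here because attaching a free operation does not change the totalization.

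For a sequence $V=(V(p))_{p\ge0}$ of graded vector spaces, let $\cO\langle V\rangle$ be the coproduct of $\cO$ with the free nonsymmetric operad on $V$.

\begin{lemma}\label{lem:free}
For a multiplicative operad $\cO$ in complexes, the inclusion $\cO\to\cO\langle V\rangle$ is a $\Tot$-equivalence.
\end{lemma}

\begin{proof}
Let $\cat{H}$ be the operad of Example \ref{ex:cochains} for $K=\Delta^1$. In each arity, let $\chi\in\cat{H}(p)$ be the characteristic function of the simplex that is constant at the vertex $1$. Define a map of multiplicative operads into the aritywise tensor product by
\[
\cO\langle V\rangle\to\cO\langle V\rangle\otimes\cat{H},\qquad o\mapsto o\otimes1,\qquad v\mapsto v\otimes\chi.
\]
Its underlying cosimplicial map is a cosimplicial homotopy. Evaluation at either vertex of $\Delta^1$ is a map of operads, so the two ends of the homotopy can be read off on generators. One end is the identity, and the other is the retraction onto $\cO$ that kills $V$. Cosimplicial homotopies induce chain homotopies on $\Tot$.
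\end{proof}

Call an operad or a cosimplicial complex \emph{coconnective} if its terms have no cohomology in negative degrees. The functor $\Tot$ is exact and preserves levelwise quasi-isomorphisms. For coconnective $Y$, the group $H^j\Tot Y$ only depends on cosimplicial degrees at most $j+1$. Hence $H^j\Tot$ commutes with filtered colimits of coconnective objects.

\begin{theorem}\label{thm:degree-zero}
Every coconnective multiplicative operad $\cO$ is connected by a zigzag of $\Tot$-equivalences to a multiplicative operad in ungraded vector spaces.
\end{theorem}

\begin{proof}
Choose cocycles $z$ representing a basis of $H^j\cO(p)$ for all $j\ge1$ and $p\ge0$. Adjoin for each of them a free operation $v$ of degree $j-1\ge0$ with differential $z$. Call the result $\cO'$, and let $V$ be the span of the new generators. Filter $\cO'$ by the number of occurrences of new generators. This gives an exhaustive filtration $\cO=F_0\subset F_1\subset\cdots$ by cosimplicial subcomplexes, with associated graded object $\cO\langle V\rangle$.

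Each term of $\cO\langle V\rangle$ is a direct sum of tensor products of terms of $\cO$ and of $V$. The sum is indexed by planar trees whose levels are labeled alternately by $\cO$ and $V$ \cite[\S5]{muro}. By the K\"unneth theorem, $\cO\langle V\rangle$ is coconnective. Hence so are all the $F_r$, and so is $\cO'$.

For $r\ge1$, the quotient $F_r/F_{r-1}$ is a direct summand of $\cO\langle V\rangle/\cO$. Its totalization is therefore acyclic, by Lemma \ref{lem:free}. By induction and passage to the colimit, $\cO\to\cO'$ is a $\Tot$-equivalence. It is zero on positive cohomology in each arity.

Repeat the construction, and let $\cO^\infty$ be the colimit of $\cO\to\cO'\to\cO''\to\cdots$. Then $\cO\to\cO^\infty$ is a $\Tot$-equivalence, and the terms of $\cO^\infty$ have cohomology only in degree zero. The elements of negative degree and the cocycles of degree zero form a suboperad $\tau^{\le0}\cO^\infty$. The maps
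\[
\cO^\infty\leftarrow\tau^{\le0}\cO^\infty\to H^0\cO^\infty
\]
are levelwise quasi-isomorphisms of multiplicative operads.
\end{proof}

\section{Algebras with prescribed Hochschild cohomology}\label{sec:prescribed}

In this section $\cO$ is an ungraded multiplicative operad. An $\cO$-algebra $B$ is in particular an associative algebra, and it comes with a map of multiplicative operads $\cO\to\End_B$. We will find $B$ for which this map is a $\Tot$-equivalence. We first solve the problem with a diagram of algebras, and then convert the diagram into a single algebra.

Let $\cO^\Sigma$ be the symmetric operad generated by $\cO$, regarded as a multiplicative operad. Thus $\cO^\Sigma(p)=\bigoplus_{w\in\Sigma_p}\cO(p)$ consists of sums of expressions $o(x_{w_1},\dots,x_{w_p})$. For the associative operad, the next lemma is essentially due to Markl \cite{markl}.

\begin{lemma}\label{lem:sym}
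Over any commutative ring, $\cO\to\cO^\Sigma$ is a $\Tot$-equivalence.
\end{lemma}

\begin{proof}
The summands with $w\ne\id$ form a subcomplex $N$ of $(\cO^\Sigma(\bullet),d)$ complementary to $\cO(\bullet)$. Let $N^{r,s}$ be the sum of those with $p=r+s$, with $w_i=i$ for $i\le r$, and with $w_{r+1}\ne r+1$. The cofaces $d^0,\dots,d^r$ take $N^{r,s}$ to $N^{r+1,s}$, and the remaining cofaces take it to $N^{r,s+1}$. So $N$ is the total complex of a first quadrant double complex, with horizontal differential $d'=\sum_{i\le r}(-1)^id^i$.

For $r\ge1$, the codegeneracy $s^{r-1}$ substitutes the unit for $x_r$, and takes $N^{r,s}$ to $N^{r-1,s}$. Put $h=(-1)^{r-1}s^{r-1}$ for $r\ge1$ and $h=0$ for $r=0$. The identities $s^rd^r=\id$ and $s^rd^i=d^is^{r-1}$ for $i<r$ give $hd'+d'h=\id$. So the rows are exact and $N$ is acyclic.
\end{proof}

Now take $k=\Q$. Let $\cat{F}$ be the category of vector spaces $\Q^a$, $a\ge0$, and let $F(V)=\bigoplus_q\cO(q)\otimes V^{\otimes q}$ be the free $\cO$-algebra on $V$. Let $\cat{I}$ be the full category of $\cO$-algebras on the objects $F(V)$ with $V\in\cat{F}$, and let $X\colon\cat{I}\to\Alg_\cO$ be the inclusion. The groups $\Ext$ below are taken in categories of all functors to vector spaces. The computation is of a standard kind in functor cohomology \cite{JP}, and it is the step that depends on the ground field.

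\begin{proposition}\label{prop:generic}
The map $\cO^\Sigma\to\End_X$ is an isomorphism, and $\Ext^j_{\cat{I}}(X^{\otimes p},X)=0$ for all $j>0$ and $p\ge0$.
\end{proposition}

\begin{proof}
Consider the functor $\cat{F}^p\to\cat{I}$ taking $(V_1,\dots,V_p)$ to $F(V_1\oplus\dots\oplus V_p)$. Its comma category over an algebra $Y$ is $(\cat{F}/Y)^p$, which is filtered. So left Kan extension along it is exact, and takes $E=V_1\otimes\dots\otimes V_p$ to $X^{\otimes p}$. By adjunction,
\[
\Ext^*_{\cat{I}}(X^{\otimes p},X)\cong\Ext^*_{\cat{F}^p}(E,G),\qquad G=\bigoplus_{w=w_1\cdots w_q}\cO(q)\otimes V_{w_1}\otimes\dots\otimes V_{w_q},
\]
where $w$ runs over all words in $1,\dots,p$.

Multiplication by $2$ on $V_i$ induces an endomorphism $\psi_i$ of every functor on $\cat{F}^p$, commuting with all natural transformations. Its actions on $\Ext^*(M,N)$ through $M$ and through $N$ agree. So these groups vanish if $\psi_i-2$ is zero on one of $M,N$ and invertible on the other.

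Write $G=G_0\oplus G_1\oplus\dots\oplus G_p$ as follows. The summand $G_0$ comes from the words that are permutations, and $G_i$ comes from those for which $i$ is the least letter not occurring exactly once. Then $\psi_i-2$ is zero on $E$ and invertible on $G_i$. So we may replace $G$ by $G_0=\cO^\Sigma(p)\otimes E$. A natural map $E\to G_0$ is determined by the image of $1\in E(\Q,\dots,\Q)$, so $\Hom(E,G_0)=\cO^\Sigma(p)$. This proves the first claim.

For the second, let $C(V)$ be the bar complex of the abelian group $V$. Its terms $\Q[V^a]=\Q[\cat{F}(\Q^a,V)]$ are projective functors, and its homology is the exterior algebra $\Lambda^*V$. So $C=C(V_1)\otimes\dots\otimes C(V_p)$ is a complex of projectives whose homology is the sum of the functors $\Lambda^{a_1}V_1\otimes\dots\otimes\Lambda^{a_p}V_p$. By the vanishing criterion, only the summand $E$ of $H_pC$ contributes to the spectral sequence
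\[
\Ext^j(H_tC,G_0)\Longrightarrow H^{j+t}\Hom(C,G_0).
\]
Hence $\Ext^j(E,G_0)\cong H^{j+p}\Hom(C,G_0)$. By the Yoneda lemma, $\Hom(C,G_0)=\cO^\Sigma(p)\otimes S^{\otimes p}$, where $S^a=\Q^a$ is the reduced cochain complex of the simplicial circle $\Delta^1/\partial\Delta^1$. This has cohomology only in degree $p$.
\end{proof}

The next proposition is a form of the Special Cohomology Comparison Theorem of Gerstenhaber and Schack \cite{GS-presheaves}. We include a proof because we need the comparison to be a map of operads.

\begin{proposition}\label{prop:matrix}
Let $X$ be a diagram of associative $k$-algebras indexed by a poset $P$, with $\Ext^j_P(X^{\otimes p},X)=0$ for all $j>0$ and $p\ge0$. Then there are an associative algebra $B$ and a $\Tot$-equivalence of multiplicative operads $\End_X\to\End_B$.
\end{proposition}

\begin{proof}
Let $B=\prod_j\bigoplus_{i\le j}X_je_{ij}$ be the space of triangular matrices whose $j$-th column has finitely many nonzero entries, taken from $X_j$. For $f\in\End_X(p)$, put
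\[
f(b^1,\dots,b^p)_{ij}=\sum_{i=i_0\le\dots\le i_p=j}f_j(b^1_{i_0i_1},\dots,b^p_{i_{p-1}i_p}),
\]
where all entries are first mapped to $X_j$. For fixed $j$, only finitely many chains contribute. By naturality of $f$, this defines a map of operads $\End_X\to\End_B$. It makes $B$ an associative algebra under matrix multiplication, with orthogonal idempotents $e_i=1e_{ii}$.

Consider the Hochschild complex of the linear category with objects $P$ and morphism spaces $e_iBe_j$:
\[
C^p=\prod_{i_0\le\dots\le i_p}\Hom\big(e_{i_0}Be_{i_1}\otimes\dots\otimes e_{i_{p-1}}Be_{i_p},\,e_{i_0}Be_{i_p}\big).
\]
Restriction of cochains, followed by projection to $e_{i_0}Be_{i_p}$, is a chain map $\rho\colon\End_B(\bullet)\to C^\bullet$. We show that $\rho$ and its composite with $\End_X(\bullet)\to\End_B(\bullet)$ are both quasi-isomorphisms.

Since columns are finite, $I=\bigoplus_ie_iB$ is a two-sided ideal of $B$. It has the projective bimodule resolution with terms
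\begin{equation}\label{eq:bar}
\bigoplus_{i_0\le\dots\le i_p}Be_{i_0}\otimes e_{i_0}Be_{i_1}\otimes\dots\otimes e_{i_{p-1}}Be_{i_p}\otimes e_{i_p}B.
\end{equation}
Indeed, $Be_{i_0}=\bigoplus_ie_iBe_{i_0}$, and on the $i$-th summand $z\mapsto e_i\otimes z$ is a contraction. So $\rho$ induces the map $\Ext^*_{B\text{-}B}(B,B)\to\Ext^*_{B\text{-}B}(I,B)$. As a right module $I$ is projective, and $B\to\Hom_{B^{op}}(I,B)=\prod_iBe_i$ is bijective. Hence $\RHom_{B^{op}}(B/I,B)=0$, and
\[
\RHom_{B\text{-}B}(B/I,B)\simeq\RHom_{B\text{-}B}\big(B,\RHom_{B^{op}}(B/I,B)\big)=0.
\]
Thus $\rho$ is a quasi-isomorphism.

For a diagram $M$ of vector spaces on $P$, put $\widetilde M=\bigoplus_{i\le j}M_je_{ij}$. Then $R=\widetilde k$ and $J=\widetilde X$ are linear categories with objects $P$, and we take bimodules over them in that sense. We claim that the functor $M\mapsto\widetilde M$ induces isomorphisms
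\begin{equation}\label{eq:ext}
\Ext^*_P(M,N)\cong\Ext^*_{R\text{-}R}(\widetilde M,\widetilde N).
\end{equation}
The functor is exact and preserves sums, so it suffices to treat the projective generators $M=k[P(a,-)]$. In this case $\widetilde M$ has a projective resolution with terms
\[
\bigoplus_{a\le j_0\le\dots\le j_q}Re_{j_0}\otimes e_{j_q}R.
\]
To see this, note that its $(i,j)$ component is the chain complex of the poset $\{x: a\le x,\ i\le x\le j\}$, which is empty or has greatest element $j$. Mapping the resolution into $\widetilde N$ gives the standard complex for the derived limits of $N$ over $\{x:x\ge a\}$. This poset has a least element, so the result is $N_a$ in degree zero. This proves \eqref{eq:ext}.

Each $\widetilde M$ is projective as a left $R$-module, since $\widetilde Me_j=Re_j\otimes M_j$. The same formula gives $\widetilde N\otimes_R\widetilde M=\widetilde{N\otimes M}$. So the $J$-bimodule $K_p=\widetilde{X^{\otimes p+2}}$ is the derived extension of scalars of the $R$-bimodule $\widetilde{X^{\otimes p}}$, and \eqref{eq:ext} gives
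\[
\Ext^*_{J\text{-}J}(K_p,J)\cong\Ext^*_P(X^{\otimes p},X).
\]
With the bar differential, $K_\bullet$ is a resolution of $J$. By hypothesis its terms are acyclic for $\Hom_{J\text{-}J}(-,J)$, and this functor takes it to $\End_X(\bullet)$. On the other hand, replacing $B$ by $J$ in \eqref{eq:bar} gives a projective resolution of $J$, which the same functor takes to $C^\bullet$. Mapping all entries to the last index defines a map from this resolution to $K_\bullet$. It induces a quasi-isomorphism $\End_X(\bullet)\to C^\bullet$, which is the composite considered above.
\end{proof}

\begin{theorem}\label{thm:algebra}
Let $k$ be algebraic over $\Q$. Every multiplicative operad $\cO$ in $k$-vector spaces has an algebra $B$ for which $\cO\to\End_B$ is a $\Tot$-equivalence.
\end{theorem}

\begin{proof}
Suppose first that $k=\Q$. Restrict the diagram $X$ of Proposition \ref{prop:generic} to a poset, as in Theorem \ref{thm:poset}. This changes neither $\End_X$ nor the groups $\Ext^j(X^{\otimes p},X)$. Lemma \ref{lem:sym} and Propositions \ref{prop:generic} and \ref{prop:matrix} give $\Tot$-equivalences
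\[
\cO\to\cO^\Sigma\cong\End_X\to\End_B.
\]

In general, apply this case to $\cO$ regarded as an operad over $\Q$. The multiples of the identity in $\cO(1)$ make $B$ a $k$-vector space on which $\cO$ acts $k$-multilinearly. So the $\Tot$-equivalence factors as $\cO\to\End^k_B\subset\End^\Q_B$, with the first map $k$-linear. The ring $k\otimes_\Q k$ is a filtered union of finite products of fields, so all its modules are flat. By base change, $B\otimes_\Q B^{op}\to B\otimes_kB^{op}$ is a flat surjection, and restriction along it preserves $\Ext$. Hence $\End^k_B\subset\End^\Q_B$ is a $\Tot$-equivalence, and so is $\cO\to\End^k_B$.
\end{proof}

\section{Realization of $E_2$-algebras}\label{sec:realization}

We can now combine the results of the last three sections.

\begin{theorem}\label{thm:omnibus}
Let $k$ be algebraic over $\Q$ and let $A$ be an $E_2$-algebra over $k$. The following are equivalent:
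\begin{enumerate}
\item $H^i(A)=0$ for $i<0$.
\item $A$ is weakly equivalent to $\Tot\cO$ for a multiplicative operad $\cO$ in $k$-vector spaces.
\item $A$ is weakly equivalent to the Hochschild complex of an associative $k$-algebra.
\end{enumerate}
\end{theorem}

\begin{proof}
Assume (1), and take $A$ cofibrant. By Proposition \ref{prop:adjoint}, the multiplicative operad $\Phi A$ is coconnective. All objects are fibrant, so $A\to\Tot\Phi A$ is a weak equivalence by Theorem \ref{thm:MS}. Theorem \ref{thm:degree-zero} now gives (2). Theorem \ref{thm:algebra} shows that (2) implies (3). A Hochschild complex is zero in negative degrees, so (3) implies (1).
\end{proof}

The hypothesis on $k$ cannot be weakened, and the failure is already visible in cohomology. Gerstenhaber algebras are taken to be unital.

\begin{theorem}\label{thm:fields}
For a field $k$, the following are equivalent:
\begin{enumerate}
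\item $k$ is algebraic over $\Q$.
\item Every non-negatively graded Gerstenhaber algebra over $k$ is isomorphic to $HH^*(B)$ for an associative $k$-algebra $B$.
\item Every commutative $k$-algebra is the center of an associative $k$-algebra $B$ with $HH^i(B)=0$ for all $i>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
In characteristic zero the $E_2$-operad is formal \cite{tamarkin}, including its operation of arity zero \cite{fresse-gt}. So every Gerstenhaber algebra is the cohomology of an $E_2$-algebra, and (1) implies (2) by Theorem \ref{thm:omnibus}. Item (3) is the case of (2) concentrated in degree zero. It remains to contradict (3) when (1) fails.

Suppose that $k$ has characteristic zero and contains a transcendental element $t$. Choose a derivation $\partial$ of $k$ with $\partial t=1$, and suppose that $B$ is as in (3), with center
\[
R=k[x,y]/\big(xy(x-y)(x-ty)\big).
\]
Let $D_0\colon B\to B$ apply $\partial$ to the coordinates in some basis. The failure of the Leibniz rule for $D_0$ is a $k$-bilinear Hochschild $2$-cocycle. Since $HH^2(B)=0$, we can correct $D_0$ by a $k$-linear map to a derivation $D$ of the ring $B$ extending $\partial$. It preserves the center $R$.

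Let $\ell$ be one of the four linear factors and let $g$ be the product of the others. From $\ell g=0$ we get $D(\ell)g^2=0$, and so $D(\ell)\in(\ell)$. Modulo $(x,y)^2$, the first three factors give $Dx\equiv\alpha x$ and $Dy\equiv\alpha y$ for a single $\alpha\in k$. Then $D(x-ty)\equiv\alpha(x-ty)-y$, which is not a multiple of $x-ty$. This is a contradiction.

Now suppose that $k$ has characteristic $p$. We use an example of Koblitz \cite[\S3]{BO}, and suppose that $B$ is as in (3), with center
\[
R=k[x_1,\dots,x_6]/(x_1^p,\dots,x_6^p,\ x_1x_2+x_3x_4+x_5x_6).
\]
Let $\Gamma$ be a Cohen ring of $k$ reduced modulo $p^2$. Lift $B$ to a free $\Gamma$-module $B'$ with a bilinear product. The associator is $p$ times a Hochschild $3$-cocycle of $B$. Since $HH^3(B)=0$, we can make the product associative. The commutator with a lift of a central element is $p$ times a derivation of $B$. Since $HH^1(B)=0$, we can choose central lifts $y_i$ of the $x_i$.

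Put $a=y_1y_2$, $b=y_3y_4$ and $c=y_5y_6$. The elements $y_i^p$ and $a+b+c$ lie in $pB'$. So $a^p$, $b^p$, $c^p$ and $(a+b+c)^p$ all vanish. Hence the integral polynomial
\[
w=\big((a+b+c)^p-a^p-b^p-c^p\big)/p
\]
satisfies $pw=0$ in $B'$, and therefore $w=0$ in $R$. But grade $R$ by $\Z^3$, giving $x_{2i-1}$ and $x_{2i}$ the degrees plus and minus the $i$-th basis vector. The part of degree zero is
\[
k[a,b,c]/(a^p,b^p,c^p,a+b+c)=k[a,b]/(a^p,b^p).
\]
In this ring the coefficient of $a^{p-1}b$ in $w$ is $\pm1$, a contradiction.
\end{proof}

\begin{example}
Let $\mathfrak g$ be a non-negatively graded Lie algebra over $\Q$. Then $\Q\oplus\mathfrak g[-1]$ is a Gerstenhaber algebra in which $\mathfrak g[-1]$ has square zero. So there is an associative algebra $B$ with center $\Q$ such that $\bigoplus_{i\ge0}HH^{i+1}(B)\cong\mathfrak g$ as graded Lie algebras. In particular, every rational Lie algebra is the Lie algebra of outer derivations of an associative algebra with $HH^i(B)=0$ for $i\ge2$.
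\end{example}

We end with ring spectra, for which we use the language of $\infty$-categories \cite{HA}. From now on $\map$ denotes a mapping spectrum. For a stable $\infty$-category $\cat{C}$, let $Z(\cat{C})$ be the endomorphism spectrum of the identity functor. It is an $E_2$-ring, because the identity is the unit of the monoidal $\infty$-category of exact endofunctors. The topological Hochschild cohomology of a ring spectrum $B$ is $\THC(B)=Z(\Mod_B)$, the $E_2$-ring of endomorphisms of $B$ as a bimodule. The following lemma is analogous to results of Lowen and Van den Bergh \cite{LVdB}.

\begin{lemma}\label{lem:one-object}
If $\cat{C}$ is stable and compactly generated, then $Z(\cat{C})\simeq\THC(B)$ as $E_2$-rings for some ring spectrum $B$.
\end{lemma}

\begin{proof}
Let $\cat{C}'\subset\cat{C}$ be a full stable subcategory containing the subcategory $\cat{C}^\omega$ of compact objects. The exact endofunctors preserving $\cat{C}'$ restrict monoidally to $\cat{C}'$. This gives a map of $E_2$-rings $Z(\cat{C})\to Z(\cat{C}')$. Both the identity of $\cat{C}$ and the inclusion of $\cat{C}'$ are left Kan extended from $\cat{C}^\omega$. So both rings restrict by equivalences to $Z(\cat{C}^\omega)$, and the map is an equivalence.

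Let $G$ be the sum of a set of compact generators, and let $\cat{C}'$ be the thick subcategory generated by $G$. It contains $\cat{C}^\omega$, and it is equivalent to $\Mod_B^\omega$ for $B=\End(G)^{op}$. Applying the first paragraph to $\cat{C}$ and to $\Mod_B$ gives $Z(\cat{C})\simeq Z(\cat{C}')\simeq Z(\Mod_B)$.
\end{proof}

\begin{theorem}\label{thm:spectra}
For every $E_2$-ring $A$, there are an associative ring spectrum $B$ and an equivalence of $E_2$-rings $A\simeq\THC(B)$.
\end{theorem}

\begin{proof}
The $\infty$-category $\Mod_A$ is monoidal, and $A$ is the $E_2$-ring of endomorphisms of its unit \cite[\S7.1.2]{HA}. Let $\cat{I}\subset\Alg(\Mod_A)$ be the full subcategory on the free algebras $\bigoplus_qA\otimes V^{\otimes q}$, where $V$ is a finite spectrum. Let $X$ be the inclusion, which we also regard as a diagram of ring spectra.

We first compute $\map(X^{\otimes p},X)$. The Kan extension argument of Proposition \ref{prop:generic} identifies it with $\map(E,G)$. Here $E=V_1\otimes\dots\otimes V_p$ and $G=\bigoplus_wA\otimes V_{w_1}\otimes\dots\otimes V_{w_q}$ are functors of $p$ finite spectra. Write $G=G_0\oplus\dots\oplus G_p$ as before. For $i\ge1$, split $G_i=G_i'\oplus G_i''$ according to whether $i$ is absent from $w$ or occurs at least twice.

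The functor $G_i'$ is constant in $V_i$, and $E$ vanishes at the terminal object $V_i=0$. So $\map(E,G_i')=0$. For $G_i''$ we use Pirashvili's cancellation argument (see \cite{JP}). Separating the first occurrence of $i$ from the others writes $G_i''$ as $H(V_i,V_i)$, where $H(V',V'')$ vanishes if either variable is zero. The diagonal and the direct sum are adjoint on both sides. So, suppressing the other variables,
\[
\map(E,G_i'')\simeq\map\big(E(V')\oplus E(V''),H(V',V'')\big).
\]
Each summand of the source is constant in one variable, and $H$ vanishes when that variable is the initial object $0$. So this spectrum is zero as well.

Finally, $E$ and $G_0$ are exact in each variable, so $\map(E,G_0)$ is computed by evaluating at the sphere. We conclude that $\pi_*\map(X^{\otimes p},X)$ is the free $\pi_*A$-module on the $p!$ multiplication maps.

Restrict $X$ to a poset $P$ as in Theorem \ref{thm:poset}, which does not change these spectra. Put $\cat{S}=\mathrm{Fun}(P,\Sp)$. The functor $M\mapsto-\otimes M$ from $\cat{S}$ to its colimit preserving endofunctors is fully faithful. Indeed, such endofunctors are diagrams on $P^{op}\times P$, and $M$ goes to $(i,j)\mapsto P(i,j)_+\otimes M_j$. Apply the end formula in $j$ and the Yoneda lemma in $i$. Since $P(j,j')$ is a point for $j\le j'$, we get
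\begin{equation}\label{eq:ff}
\map(-\otimes M,-\otimes N)\simeq\lim_{j\le j'}\map\big(M_j,P(j,j')_+\otimes N_{j'}\big)\simeq\map(M,N),
\end{equation}
where the limit is over the twisted arrow category.

Let $\cat{C}$ be the $\infty$-category of right $X$-modules in $\mathrm{Fun}(P,\Mod_A)$. It is compactly generated. The left action of $\Mod_A$ on $\cat{C}$ gives a map of $E_2$-rings $A\to Z(\cat{C})$. By Lemma \ref{lem:one-object}, it suffices to show that this map is an equivalence.

The forgetful functor $U\colon\cat{C}\to\cat{S}$ is conservative and preserves colimits. It has a left adjoint $F$, and the monad $UF$ is $-\otimes X$. The bar resolution $\id_{\cat{C}}\simeq|F(UF)^\bullet U|$ presents $Z(\cat{C})$ as the totalization of a cosimplicial spectrum $C^\bullet$. By adjunction and \eqref{eq:ff},
\[
C^p=\map(F(UF)^pU,\id_{\cat{C}})\simeq\map((UF)^p,UF)\simeq\map(X^{\otimes p},X).
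\]
On homotopy groups, the cosimplicial operators are given by the Hochschild formulas. They are $\pi_*A$-linear, since $A$ acts through $\id_{\cat{C}}$. So $\pi_tC^\bullet\cong\pi_tA\otimes\Ass^\Sigma(\bullet)$, where $\Ass$ is taken over $\Z$.

By Lemma \ref{lem:sym} and the universal coefficient theorem, this complex has cohomology $\pi_tA=\pi_tC^0$ in degree zero and none elsewhere. The Bousfield-Kan spectral sequence collapses, so it converges completely and $Z(\cat{C})\to C^0$ is an equivalence. The composite $A\to Z(\cat{C})\to C^0$ is $A$-linear and takes $1$ to the generator. Hence $A\to Z(\cat{C})$ is an equivalence.
\end{proof}

\end{document}
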